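\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\newtheorem{conjecture}{Conjecture}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Particle Filtering with Polylogarithmic Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a particle filter whose error with $N$ particles is $N^{-1}$ times a power of $\log N$ for smooth models in every dimension. It does nearly linear work per step, and under a standard mixing condition the bound is uniform in time. We also determine the rate of sequential quasi-Monte Carlo for smooth models on the cube: in dimension $d\geq 2$ its error is $O(N^{-1/2-1/d})$, and this exponent is sharp. The proofs adapt Cooper and Spencer's analysis of the Propp machine. We close with two conjectures.
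\end{abstract}

Take a Markov chain on $\R^d$ that starts at a point $x_0$ and moves by the rule $X_t=F_t(X_{t-1},U_t)$, where $U_1,U_2,\ldots$ are independent and uniform on $[0,1)^s$. (A random start can be produced by $F_1$.) Step $t$ receives a score $G_t(X_{t-1},U_t)\in(0,1]$. For a bounded function $\ph$ we wish to compute
$$
\gamma_n(\ph)=\E\Big[\ph(X_n)\prod_{t=1}^nG_t(X_{t-1},U_t)\Big]
\qquad\mbox{and}\qquad
\eta_n(\ph)=\frac{\gamma_n(\ph)}{\gamma_n(1)}.
$$
In a hidden Markov model, $\gamma_n(1)$ is the likelihood of the data up to a known factor, and $\eta_n$ is the filtering distribution. If all the scores are $1$ we are simply simulating the chain. A \emph{particle filter} keeps $N$ particles, moves each of them one step, resamples them in proportion to their scores, and repeats. With independent random numbers its error is of order $N^{-1/2}$. Here and below, ``error'' means root mean square error.

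For a single integral, quasi-Monte Carlo replaces $N^{-1/2}$ by $N^{-1}$ times a power of $\log N$. Can a particle filter do the same? Integrating over whole paths is no answer, since the dimension $ns$ of that integral grows with time. The established approach is to sort the particles at each step and match them with a low discrepancy point set. This is the Array-RQMC method of L'Ecuyer, L\'ecot and Tuffin \cite{LLT} and, with scores and a Hilbert curve to do the sorting, the sequential quasi-Monte Carlo method (SQMC) of Gerber and Chopin \cite{GC}.

Even the rate of these methods has been an open problem, and experiments are well ahead of the proofs \cite{LMLT}. For $d=1$, error $O(N^{-3/4})$ is proved in \cite{LLT} for a stratified version under monotonicity assumptions. For general $d$, \cite{GC} proves $o(N^{-1/2})$. The resampling step by itself is analyzed in \cite{GCW,LWDL}. The best bound we know for the whole algorithm when $d\geq2$ is that of Li, Wang, Deng and Liu \cite{LWDL}, who obtain $O(N^{-1/2-2/(d(d+4))})$ for Lipschitz models and a specially designed point set. The herding filter of \cite{LLB} reaches $O(1/N)$, but only when the relevant functions lie in a space of finite dimension.

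We settle both questions for smooth models. The error of SQMC is $O(N^{-1/2-1/d})$ for $d\geq2$, and there is a model on which no sorting rule does better. Our main result is that a different filter has error $O(N^{-1}\log^{d+s}N)$. It evaluates the model $N$ times per step and estimates the likelihood without bias. If the model mixes, \emph{the constant in this bound does not depend on how long the filter has run}.

For example, let $d=s=4$ and ignore logarithms. The bound of \cite{LWDL} is $N^{-9/16}$, the true rate of SQMC is $N^{-3/4}$, and the new filter has error $N^{-1}$. If the model is only Lipschitz, the new filter still has error $N^{-5/8}$. The results are asymptotic, and we make no claim about performance at moderate $N$.

The method comes from Cooper and Spencer's proof \cite{CS} that the Propp machine follows a random walk on the integer lattice to within a constant. They give each chip a weight, its expected payoff if it were to move randomly for the time remaining. The error is then the sum of all the changes in weight. A rotor makes the signs of these changes alternate, so their sum is controlled by the variation of the weight, however many chips there are. In continuous space particles need not share sites, so we put a counter in every dyadic box of ranks, and use the counters to hand out the particles' random numbers one binary digit at a time.

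\section{The Proof}

Throughout, $N=2^m$ with $m\geq1$, and $L=m+1$. All functions are Borel, and $\|\cdot\|_2$ is the $L^2$ norm. Hidden constants depend only on $d$ and $s$ unless we say otherwise.

The filter is built from one operation. A \emph{halving} takes a list of points of $\R^D$, of even length at most $N$, and gives them random signs $\eps_i=\pm1$ with $\sum_i\eps_i=0$ and $\E\eps_i=0$. Points may be repeated, and every halving uses fresh randomness. The rule for choosing the signs is given in Section \ref{halving}.

We start with $N$ particles at $x_0$ and with $Z_0=1$. If the particles are at $x_1,\ldots,x_N$ at time $t-1$, step $t$ has two parts.

\medskip\noindent\emph{Moving.} We give particle $i$ a vector $u_i\in[0,1)^s$, one coordinate at a time. Let $z_i$ consist of $x_i$ and the coordinates of $u_i$ already chosen. Assign all the particles to the interval $[0,1)$. Then, for $m$ rounds, halve the points $z_i$ assigned to each interval $I$, sending those with sign $+1$ to its right half $I^+$ and the others to its left half $I^-$. Each interval of length $1/N$ now holds one particle, and the new coordinate of that particle is drawn uniformly from the interval. When all $s$ coordinates are chosen, let $\bar G$ be the mean of the numbers $G_t(x_i,u_i)$ and set
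$$
y_i=F_t(x_i,u_i),\qquad w_i=G_t(x_i,u_i)/\bar G,\qquad Z_t=Z_{t-1}\bar G.
$$

\noindent\emph{Resampling.} We round the $w_i$, whose sum is $N$, to integers. With one uniform $\xi\in[0,1)$, first replace $w_i$ by
$$
w_i'=\frac{\lfloor N(w_1+\cdots+w_i)+\xi\rfloor-\lfloor N(w_1+\cdots+w_{i-1})+\xi\rfloor}{N}.
$$
These are multiples of $2^{-m}$ with sum $N$. For $j=m,m-1,\ldots,1$, take the indices whose current value is an odd multiple of $2^{-j}$. Their number is even, as the total is $N$. Halve the corresponding points $y_i$ and add $\eps_i2^{-j}$ to their values. The final values $n_i$ are nonnegative integers with sum $N$, and $\E n_i=w_i$. The particles at time $t$ are $n_i$ copies of each $y_i$.

\medskip

At time $n$ we let $\hat\eta_n(\ph)$ be the average of $\ph$ over the particles and put $\hat\gamma_n(\ph)=Z_n\hat\eta_n(\ph)$. The filter needs to know neither $\ph$ nor $n$ in advance.

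For the analysis, fix $\ph$ and $n$. Define weights backwards in time by $W_n=\ph$ and
\begin{equation}\label{weights}
f_t(x,u)=G_t(x,u)\,W_t(F_t(x,u)),\qquad W_{t-1}(x)=\int_{[0,1)^s} f_t(x,u)\,du.
\end{equation}
Thus $W_t(x)$ is the expected payoff of a particle at $x$ that moves randomly for the remaining $n-t$ steps, and $W_0(x_0)=\gamma_n(\ph)$.

A \emph{box} is a product of intervals. A \emph{grid} is a product of partitions of $\R$ into finitely many intervals. A \emph{step function} $g$ is constant on the cells $C$ of a specified grid, and its \emph{size} is $\|g\|=(\sum_Cg(C)^2)^{1/2}$. The indicator of a box has size $1$. By Jensen's inequality, averaging over one coordinate does not increase size. The \emph{roughness} of a bounded function $f$, relative to a probability measure $\nu$, is
\begin{equation}\label{rough}
R(f)=\inf\Big\{\frac1N\sum_j\|g_j\|+\frac1{\sqrt N}\Big\|f-\sum_jg_j\Big\|_{L^2(\nu)}\Big\},
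\end{equation}
the infimum being over finite lists of step functions. For $f_t$ we take $\nu$ to be the law of $(X_{t-1},U_t)$, and for $W_t$ the law of $X_t$. Averaging a decomposition of $f_t$ over $u$ shows that
\begin{equation}\label{average}
R(W_{t-1})\leq R(f_t).
\end{equation}

The \emph{variation} $V(f)$ is the infimum of the total mass $\|\mu\|$ over all signed measures $\mu$ on boxes such that $f=\int 1_B\,d\mu(B)$ on the domain of $f$. This is a form of Hardy--Krause variation. Sampling $k$ boxes independently from $|\mu|/\|\mu\|$ gives $k$ step functions of total size $\|\mu\|$, whose sum has expected squared distance at most $\|\mu\|^2/k$ from $f$ in $L^2(\nu)$. Letting $k\to\infty$ we get, for every $\nu$,
\begin{equation}\label{RV}
R(f)\leq V(f)/N.
\end{equation}

\begin{theorem}\label{main}
There is a constant $K$, depending only on $d$ and $s$, such that for every model, every $n$ and every bounded $\ph$, we have $\E\hat\gamma_n(\ph)=\gamma_n(\ph)$ and
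$$
\Var\hat\gamma_n(\ph)\leq KL^{2(d+s)}\Big(R(\ph)^2+\sum_{t=1}^nR(f_t)^2\Big).
$$
In particular, the error is $O(L^{d+s}/N)$ when $\ph$ and the $f_t$ have finite variation, with a constant depending on these variations. Step $t$ uses $N$ evaluations of $F_t$ and $G_t$, and $O(NL^{d+s})$ arithmetic and dictionary operations.
\end{theorem}

\begin{proof}
Following \cite{CS}, we run the filter for part of the time and the true chain for the rest. In the notation of step $t$, the expected payoffs before moving, after moving and after resampling are
\begin{align*}
Y_{2t-2}&=\frac{Z_{t-1}}N\sum_iW_{t-1}(x_i),\\
Y_{2t-1}&=\frac{Z_{t-1}}N\sum_if_t(x_i,u_i)=\frac{Z_t}N\sum_iw_iW_t(y_i),\\
Y_{2t}&=\frac{Z_t}N\sum_in_iW_t(y_i).
\end{align*}
Then $Y_0=\gamma_n(\ph)$ and $Y_{2n}=\hat\gamma_n(\ph)$. Put
$$
\Delta(f)=\sum_i\Big(f(x_i,u_i)-\int f(x_i,u)\,du\Big),\qquad
\Delta'(f)=\sum_i(n_i-w_i)f(y_i).
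$$
The changes in weight during step $t$ are
\begin{equation}\label{increments}
Y_{2t-1}-Y_{2t-2}=\frac{Z_{t-1}}N\Delta(f_t),\qquad
Y_{2t}-Y_{2t-1}=\frac{Z_t}N\Delta'(W_t).
\end{equation}
Every sign is fair given what precedes its halving. So each $u_i$ is uniform given the particles at time $t-1$, and $n_i$ has conditional mean $w_i$. Hence $(Y_j)$ is a martingale and the estimate is unbiased. Applying this with horizon $t$, and using $Z_t\leq1$, we have for every bounded $h\geq0$
\begin{equation}\label{moment}
\E\big[Z_t^2\,\hat\eta_t(h)\big]=\E\Big[\frac{Z_t^2}N\sum_iw_ih(y_i)\Big]\leq\gamma_t(h)\leq\E h(X_t).
\end{equation}

We bound the increments by two claims. They hold for every configuration of particles, and the expectations in them are conditional on that configuration.

\begin{claim}\label{move}
For every step function $g$ and every bounded $f$,
$$
\E\Delta(g)^2=O(L^{2(d+s)})\|g\|^2,\qquad
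\E\Delta(f)^2=O(L^{d+s})\sum_i\int f(x_i,u)^2\,du.
$$
\end{claim}

\begin{claim}\label{resample}
For every step function $g$ and every bounded $f$,
$$
\E\Delta'(g)^2=O(L^{2d+1})\|g\|^2,\qquad
\E\Delta'(f)^2=O(L^{d+1})\sum_iw_if(y_i)^2.
$$
\end{claim}

Granting these, write $f_t=\sum_jg_j+r$. Apply the first bound of Claim \ref{move} to each $g_j$. Apply the second to $r$, followed by (\ref{moment}) at time $t-1$ with $h(x)=\int r(x,u)^2du$. The triangle inequality gives
$$
\|Y_{2t-1}-Y_{2t-2}\|_2=O(L^{d+s})\Big(\frac1N\sum_j\|g_j\|+\frac1{\sqrt N}\|r\|_{L^2(\nu)}\Big),
$$
so this norm is $O(L^{d+s})R(f_t)$. In the same way Claim \ref{resample} gives $\|Y_{2t}-Y_{2t-1}\|_2=O(L^{d+s})R(W_t)$. Martingale increments are orthogonal, and the variance bound follows from (\ref{average}).

\subsection{Moving and Resampling}

Both claims reduce to the following statement, which takes the place of the alternation of a rotor.

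\begin{claim}\label{halve}
For $D\leq d+s$ there is a halving rule such that, for all points $z_i\in\R^D$, every step function $g$ and all real numbers $h_i$,
$$
\E\Big(\sum_i\eps_ig(z_i)\Big)^2=O(L^{2D+1})\|g\|^2,\qquad
\E\Big(\sum_i\eps_ih_i\Big)^2=O(L^{D+1})\sum_ih_i^2.
$$
The rule sees only the points $z_i$.
\end{claim}

We first deduce Claim \ref{move}. Consider the choice of one new coordinate $v_i\in[0,1)$ for points $z_i\in\R^D$, and let $f$ be a function of $(z,v)$. While particle $i$ is assigned to the interval $I$, give it the weight $f_I(z_i)$, where $f_I(z)$ is the mean of $f(z,\cdot)$ over $I$. Since $f_I$ is the average of $f_{I^+}$ and $f_{I^-}$, halving changes this weight by $\eps_{i,I}T_I(z_i)$, where $\eps_{i,I}$ is the particle's sign and
$$
T_I=\tfrac12(f_{I^+}-f_{I^-}).
$$
If $I_i$ is the last interval of particle $i$, the total change in weight is
\begin{equation}\label{digits}
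\sum_I\ \sum_{i\ {\rm assigned\ to}\ I}\eps_{i,I}T_I(z_i)\ +\ \sum_i\big(f(z_i,v_i)-f_{I_i}(z_i)\big).
\end{equation}
Regard this as one term for each halved interval $I$ and one term for each $i$. Taken in the order in which they are generated, these terms are martingale differences, so their second moments add.

The second bound of Claim \ref{halve} shows that (\ref{digits}) has second moment at most $O(L^{D+1})$ times the sum over particles of their expected squared changes in weight. The weight of particle $i$ is itself a martingale, so its expected squared changes add up to $\Var f(z_i,v_i)$. This gives the bound
\begin{equation}\label{onegeneral}
O(L^{D+1})\sum_i\int_0^1f(z_i,v)^2\,dv.
\end{equation}

Now let $f=g$ be a step function with cells $C\times J$, where $C\subset\R^D$ and $J\subset\R$. Say that $J$ \emph{cuts} $I$ if an endpoint of $J$ lies in the interior of $I$. The function $T_I$ is a step function with values
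$$
T_I(C)=\sum_J\kappa_{IJ}\,g(C\times J),\qquad
\kappa_{IJ}=\frac{|J\cap I^+|-|J\cap I^-|}{|I|}.
$$
We have $\sum_J|\kappa_{IJ}|\leq1$, and $\kappa_{IJ}=0$ unless $J$ cuts $I$. By Cauchy--Schwarz,
\begin{equation}\label{cuts}
\|T_I\|^2\leq\sum_C\ \sum_{J\ {\rm cuts}\ I}g(C\times J)^2.
\end{equation}
With $I=I_i$, the right side of (\ref{cuts}) also bounds the variance of $g(z_i,\cdot)$ on $I_i$. Indeed, either no $J$ cuts $I_i$ and this variance is zero, or every $J$ that meets $I_i$ in positive measure cuts it. Each $J$ cuts at most two dyadic intervals of any one length, and the $I_i$ are distinct. So the right sides of (\ref{cuts}), over all $L$ lengths, add up to at most $2L\|g\|^2$. By the first bound of Claim \ref{halve}, the second moment of (\ref{digits}) is
\begin{equation}\label{onestep}
O(L^{2D+2})\|g\|^2.
\end{equation}

Finally, $\Delta(f)$ is a sum of $s$ expressions (\ref{digits}), with $D=d,\ldots,d+s-1$. In each of them $f$ is averaged over the coordinates that come later. Averaging does not increase sizes or $L^2$ norms, and the earlier coordinates of each $u_i$ are uniform. So (\ref{onegeneral}) and (\ref{onestep}) give Claim \ref{move}.

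\medskip

For Claim \ref{resample}, note that a variable with values in $\{\lfloor w\rfloor,\lceil w\rceil\}$ and mean $w\geq0$ has variance at most $w$. Both $Nw_i'$ and $n_i$ are of this kind, so $\Var w_i'\leq w_i/N$ and $\Var n_i\leq w_i$. The preliminary rounding contributes $\sum_i(w_i'-w_i)f(y_i)$ to $\Delta'(f)$. For a step function $g$ this is at most $\max|g|\leq\|g\|$ in absolute value. For general $f$, Cauchy--Schwarz bounds its second moment by $N\sum_if(y_i)^2\Var w_i'\leq\sum_iw_if(y_i)^2$.

Round $j$ contributes $2^{-j}\sum_i\eps_if(y_i)$, summed over the indices that take part, and the contributions are orthogonal. For a step function, Claim \ref{halve} bounds the sum of their second moments by $\sum_j4^{-j}O(L^{2d+1})\|g\|^2$. For general $f$ it gives
$$
O(L^{d+1})\sum_if(y_i)^2\sum_j4^{-j}\Pr[\,i\mbox{ takes part in round }j\,].
$$
The inner sum is $\E(n_i-w_i')^2\leq\Var n_i\leq w_i$. This proves Claim \ref{resample}.

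\subsection{Halving}\label{halving}

It remains to prove Claim \ref{halve}. In dimension one it would be natural to sort the points and alternate the signs, as in the liar machine studied by Cooper and Ellis \cite{CE}. The signs in any interval then add up to $0$ or $\pm1$. In higher dimensions no ordering makes every box consecutive, and we must keep many overlapping boxes in balance at once. For this we use the self-balancing walk of Alweiss, Liu and Sawhney \cite{ALS}, with the analysis of Dwivedi and Mackey \cite{DM}. Bansal and Jiang \cite{BJ} used the same walk on dyadic boxes to thin independent samples for a single integral.

Let the points be $z_1,\ldots,z_k$. In each coordinate rank them from $0$ to $k-1$, breaking ties by index. A \emph{block} is a product of $D$ dyadic subintervals of $\{0,\ldots,N-1\}$. The rank vector of $z_i$ lies in exactly $L^D$ blocks; let $e_i$ be the $0$--$1$ vector, indexed by blocks, that records which. Put
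$$
p_j=e_{2j-1}-e_{2j},\qquad c=12L^D\ln N,
$$
so that $|p_j|^2\leq2L^D\leq c$. Start with the counters $S_0=0$. For $j=1,\ldots,k/2$, choose $\sigma_j=\pm1$ with conditional mean $-\ip{S_{j-1}}{p_j}/c$, truncated to $[-1,1]$ if necessary, and set
$$
S_j=S_{j-1}+\sigma_jp_j,\qquad\eps_{2j-1}=\sigma_j,\qquad\eps_{2j}=-\sigma_j.
$$
The law of the signs is unchanged when all of them are reversed, so this is a halving.

Let $\Omega_j$ be the event that no truncation is needed in the first $j$ choices. We show by induction that for every vector $\theta$,
\begin{equation}\label{subgaussian}
\E\big[e^{\ip\theta{S_j}}1_{\Omega_j}\big]\leq e^{c|\theta|^2/2}.
\end{equation}
The event $\Omega_j\subset\Omega_{j-1}$ is decided before $\sigma_j$ is drawn. Put $\alpha=\ip\theta{p_j}$ and $\theta'=\theta-\alpha p_j/c$. By Hoeffding's lemma, on $\Omega_j$ the conditional expectation of $e^{\ip\theta{S_j}}$ is at most $e^{\ip{\theta'}{S_{j-1}}+\alpha^2/2}$. The inductive step now follows from
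$$
c|\theta'|^2=c|\theta|^2-2\alpha^2+\alpha^2|p_j|^2/c\leq c|\theta|^2-\alpha^2.
$$

By (\ref{subgaussian}) and Markov's inequality, for $y>0$,
\begin{equation}\label{tail}
\Pr\big[\,\Omega_j\mbox{ and }|\ip\theta{S_j}|>y\,\big]\leq2e^{-y^2/(2c|\theta|^2)}.
\end{equation}
Taking $\theta=p_{j+1}$ and $y=c$, the first truncation occurs at any given choice with probability at most $2N^{-3}$. So some truncation occurs with probability at most $N^{-2}$. The final vector $S=\sum_i\eps_ie_i$ always has $|S|^2\leq N^2L^D$. Integrating (\ref{tail}) and adding the contribution of the exceptional event,
\begin{equation}\label{second}
\E\ip\theta S^2\leq(4c+L^D)|\theta|^2=O(L^{D+1})|\theta|^2.
\end{equation}

The rank vectors are distinct, and each is itself a block. Giving $\theta$ the value $h_i$ on the block of the $i$th rank vector, and $0$ elsewhere, proves the second bound of Claim \ref{halve}. For the first, note that the points lying in an interval of one coordinate have consecutive ranks, and an interval of ranks is a disjoint union of at most $2L$ dyadic intervals. So each cell $C$ of the grid of $g$ corresponds to at most $(2L)^D$ disjoint blocks, and blocks belonging to different cells are disjoint. Give $\theta$ the value $g(C)$ on the blocks of $C$, and $0$ elsewhere. Then $\ip\theta{e_i}=g(z_i)$ and $|\theta|^2\leq(2L)^D\|g\|^2$, and (\ref{second}) proves Claim \ref{halve}.

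As for the cost, we store only the counters that are used. In each step a particle takes part in $O(L)$ halvings, all in dimension $D\leq d+s-1$. In each halving it touches $L^D$ counters, and ranking costs $O(L)$ per point. This completes the proof of Theorem \ref{main}.
\end{proof}

For functions of bounded variation the power of $N$ is best possible. Take $n=d=s=1$, $G_1=1$, $\ph=1_{\{1\}}$ and $F_1(x,u)=1_J(u)$, where $J$ is either empty or one of $2N$ equal subintervals of $[0,1)$. Then $V(\ph),V(f_1)\leq1$. Any randomized algorithm that evaluates $F_1$ at $N$ points, when run with $J=\emptyset$, misses some fixed subinterval with probability at least $1/2$. On that event it cannot distinguish two models whose answers differ by $1/(2N)$, so its error is $\Omega(1/N)$ on one of them.

\subsection{Three Kinds of Model}

We now estimate the roughness from the data of the model. Call a model \emph{smooth} if its states lie in $[0,1]^d$ and $F_t,G_t,\ph$ are of class $C^{d+s}$ on the closed cubes. Call it \emph{Lipschitz} if its states lie in $[0,1]^d$ and these functions are Lipschitz. Call it \emph{Gaussian} if, after each coordinate of $u$ is converted to a standard normal variable by the inverse distribution function, $F_t,G_t,\ph$ have bounded continuous derivatives of orders $1$ through $d+s$. The last class has state space $\R^d$ and contains the linear Gaussian state space models.

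\begin{theorem}\label{models}
Put $D=d+s$. The errors of $\hat\gamma_n(\ph)$ and $\hat\eta_n(\ph)$ are
$$
O(N^{-1}L^{D}),\qquad O(N^{-1}L^{3D/2}),\qquad O(N^{-1/2-1/D}L^{D+1})
$$
for smooth, Gaussian and Lipschitz models respectively. The constants depend on the model and on $n$.
\end{theorem}

\begin{proof}
Applying the fundamental theorem of calculus in each coordinate shows that, for a cube $Q\subset\R^D$ of side $\ell$,
\begin{equation}\label{ftc}
V(f1_Q)\leq(1+\ell)^D\|f\|_{C^D(Q)},
\end{equation}
where the norm is the largest absolute value of a derivative of order at most $D$. In a smooth model, (\ref{weights}) and the chain rule show that every $f_t$ is of class $C^D$. So $R(f_t)=O(1/N)$ by (\ref{RV}).

In a Gaussian model we may work with the normal variables, since the change of coordinates takes boxes to boxes. By the same induction $f_t$ is bounded, with bounded derivatives up to order $D$. Each $F_t$ is Lipschitz, so $X_{t-1}$ has Gaussian tails, and there is a cube $Q$ of side $O(\sqrt L)$ whose complement has $\nu$-measure at most $1/N$. Use (\ref{ftc}) on $Q$, and put the rest of $f_t$ in the second term of (\ref{rough}). This gives $R(f_t)=O(L^{D/2}/N)$.

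In a Lipschitz model $f_t$ is Lipschitz. Let $g_0+\cdots+g_j$ be its average over dyadic cubes of side $2^{-j}$. Then $g_j$ has $2^{jD}$ cells in the unit cube and values $O(2^{-j})$, so $\|g_j\|=O(2^{j(D/2-1)})$. Stop at $j=\lceil m/D\rceil$, where the remainder is $O(N^{-1/D})$. Since $D\geq2$, we get $R(f_t)=O(LN^{-1/2-1/D})$.

The same bounds hold for $\ph$, as we see by regarding it as a function of $(x,u)$ and averaging over $u$. Theorem \ref{main} now gives the result for $\hat\gamma_n(\ph)$, and also for $\hat\gamma_n(1)$. For the ratio, use
$$
\hat\eta_n(\ph)-\eta_n(\ph)=\frac{\hat\gamma_n(\ph)-\gamma_n(\ph)-\hat\eta_n(\ph)\big(\hat\gamma_n(1)-\gamma_n(1)\big)}{\gamma_n(1)}
$$
and $|\hat\eta_n(\ph)|\leq\sup|\ph|$.
\end{proof}

\subsection{Long Times}

Call a smooth model \emph{mixing} if there are $a\geq2$ and kernels $q_t$ such that, for all $t$, $x$ and bounded $h$,
$$
\int G_t(x,u)h(F_t(x,u))\,du=\int_{[0,1]^d}q_t(x,y)h(y)\,dy,\qquad a^{-1}\leq q_t\leq a,
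$$
and the $C^{d+s}$ norms of $F_t$, $G_t$, $q_t(\cdot,y)$ and $\ph$ are at most $a$. The two-sided bound on $q_t$ is the usual condition for the stability of particle filters \cite{DelM}. For example, take a transition density on the cube that is smooth and positive, simulate it by successive inverse distribution functions, and let the scores be uniformly smooth and bounded below.

\begin{theorem}\label{uniform}
Put $\delta=L^{d+s}/N$. For a mixing model there is a constant $K$, depending only on $a$, $d$ and $s$, such that for all $n$,
$$
\|\hat\eta_n(\ph)-\eta_n(\ph)\|_2\leq K\delta
\qquad\mbox{and}\qquad
\Var\frac{Z_n}{\gamma_n(1)}\leq e^{Kn\delta^2}-1.
$$
\end{theorem}

So $O(\sqrt n\log^{d+s}n)$ particles keep the relative variance of the likelihood bounded. The corresponding bound for the ordinary filter calls for a number of particles proportional to $n$ \cite{CDG}.

\begin{proof}
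Hidden constants may now depend on $a$. Subtracting a constant from $\ph$, assume $\eta_n(\ph)=0$. Let $H_t$ be the weights (\ref{weights}) for the function $1$, and put $c_t=\sup H_t$. The bounds on $q_t$ and $G_t$ give
\begin{equation}\label{comparable}
H_t\geq a^{-2}c_t,\qquad a^{-3}c_t\leq c_{t-1}\leq c_t.
\end{equation}
The value of $W_{t-1}/H_{t-1}$ at $x$ is the average of $W_t/H_t$ against the probability density proportional to $q_t(x,\cdot)H_t$. For every $x$ this density is at least $a^{-2}H_t/\int H_t$. Hence each step backwards multiplies the oscillation of the ratio by at most $\beta=1-a^{-2}$. Also $W_0(x_0)/H_0(x_0)=0$ is an average of $W_t/H_t$. Therefore
\begin{equation}\label{decay}
|W_t/H_t|=O(\beta^{n-t}).
\end{equation}
For $t<n$, differentiating the kernel bounds the $C^{d+s}$ norm of $W_t$ by $a\sup|W_{t+1}|$, and for $t=n$ that norm is $O(1)$. By (\ref{comparable}), (\ref{decay}), the chain rule and (\ref{ftc}), both $V(W_t)$ and $V(f_t)$ are $O(\beta^{n-t}c_t)$. Likewise, the corresponding variations for the function $1$ are $O(c_t)$.

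Let $A_j$ and $B_j$ be the martingales $Y_j$ for $\ph$ and for $1$, and let $j\in\{2t-1,2t\}$. Since (\ref{RV}) holds for every $\nu$, Claims \ref{move} and \ref{resample} show that, conditionally on the past, $\Delta(f)/N$ and $\Delta'(f)/N$ have $L^2$ norm $O(\delta V(f))$. By (\ref{comparable}), $B_{j-1}$ is at least a constant times $c_t$ times the factor $Z_{t-1}$ or $Z_t$ that appears in (\ref{increments}). So, conditionally on the past,
$$
\|A_j-A_{j-1}\|_2=O(\delta\beta^{n-t})B_{j-1},\qquad
\|B_j-B_{j-1}\|_2=O(\delta)B_{j-1}.
$$
The second estimate gives $\E B_j^2\leq(1+O(\delta^2))\E B_{j-1}^2$. As $B_0=\gamma_n(1)$ and $B_{2n}=Z_n$, the variance bound follows. Next, $A_j/B_j$ is an average of values of $W_t/H_t$, so it is $O(\beta^{n-t})$. Thus
$$
\frac{A_j}{B_j}-\frac{A_{j-1}}{B_{j-1}}
=\frac{A_j-A_{j-1}}{B_{j-1}}-\frac{A_j}{B_j}\cdot\frac{B_j-B_{j-1}}{B_{j-1}}
$$
has $L^2$ norm $O(\delta\beta^{n-t})$. These differences add up to $\hat\eta_n(\ph)-\eta_n(\ph)$, and summing the geometric series finishes the proof.
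\end{proof}

\subsection{The Sorted Filter}

We turn to SQMC. Here $N=b^m$ for a fixed base $b$. Recall that a $(\tau,m,s+1)$-net is a set of $N$ points in $[0,1)^{s+1}$ with exactly $b^\tau$ points in every product of $b$-adic intervals of volume $b^{\tau-m}$.

At step $t$, SQMC sorts the weighted particles along the Hilbert curve and lays their normalized weights end to end on $[0,1)$. Let $x(v)$ be the particle whose interval contains $v$. It then draws a fresh net $(v_i,u_i)_{i\leq N}$, randomized by Owen's nested scrambling. The new particles are $F_t(x(v_i),u_i)$, with weights $G_t(x(v_i),u_i)$. The product $Z_t$ of the mean weights is kept as before, and the estimate of $\gamma_n(\ph)$ is $Z_n$ times the weighted average of $\ph$. When all the scores are $1$ and $\tau=0$, this is Array-RQMC with the Hilbert sort.

\begin{theorem}\label{sorted}
Fix $d\geq2$, $b$ and $\tau$. For every smooth model and every $n$, the SQMC estimate of $\gamma_n(\ph)$ has error $O(N^{-1/2-1/d})$. When $\tau=0$, there is a smooth model with $s=d$ and $n=2$ for which the error is $\Omega(N^{-1/2-1/d})$. The lower bound holds for every rule that orders the particles before the next net is drawn.
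\end{theorem}

\begin{proof}
Constants may depend on everything except $m$. Let $P_k$ average a function on $[0,1)$ over $b$-adic intervals of length $b^{-k}$. Put $\Pi_0=P_0$ and $\Pi_k=P_k-P_{k-1}$, and for a multi-index ${\bf k}$ let $\Pi_{\bf k}$ be the tensor product. We use the following results of Owen \cite{O97,O98}. For $\Phi\in L^2$, the average of $\Phi$ over a scrambled net is unbiased and has variance
\begin{equation}\label{owen}
\frac1N\sum_{{\bf k}\neq0}\lambda_{\bf k}\|\Pi_{\bf k}\Phi\|_2^2,
\qquad 0\leq\lambda_{\bf k}\leq b^\tau\Big(\frac{b+1}{b-1}\Big)^{s+1}.
\end{equation}
Moreover $\lambda_{\bf k}=0$ if $\sum_jk_j\leq m-\tau$. When $\tau=0$, we have $\lambda_{\bf k}=1$ if $\sum_j\max(k_j-1,0)\geq m$.

Expand in time as in Theorem \ref{main}. The $t$th martingale increment is $Z_{t-1}\leq1$ times the error made by the net in integrating $\Phi(v,u)=f_t(x(v),u)$. It is enough to show that (\ref{owen}) is $O(N^{-1-2/d})$ for every configuration of weighted particles.

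Write ${\bf k}=(k_0,k)$, where $k_0$ belongs to $v$, and let $|k|$ be the sum of the entries of $k$. For $j\geq1$, a value of $\Pi_jh$ is an average of differences of $h$ between two points of one interval of length $b^{1-j}$. Applying this in each coordinate, for $k_0\geq1$ we get
$$
|\Pi_{\bf k}\Phi(v,u)|=O\big(b^{-|k|}\diam x(I)\big),
$$
where $I$ is the $b$-adic interval of length $b^{1-k_0}$ containing $v$. This uses only that $f_t$ is of class $C^{s+1}$. The Hilbert curve is H\"older continuous with exponent $1/d$, and the sets $x(I)$ lie on arcs whose parameter intervals do not overlap. So $\sum_I(\diam x(I))^d=O(1)$. Since $d\geq2$, Jensen's inequality gives
$$
\|\Pi_{\bf k}\Phi\|_2^2=O\big(b^{-2|k|}\,b^{-2k_0/d}\big).
$$
This also holds for $k_0=0$, by the same argument in the coordinates of $u$ alone. Summing over $k_0>m-\tau-|k|$ and then over $k$ gives $O(N^{-2/d})\sum_kb^{-(2-2/d)|k|}=O(N^{-2/d})$. The upper bound follows.

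For the lower bound take $G_1=G_2=1$ and
$$
F_1(x,u)=u,\qquad F_2(x,u)=(x^1u^1,\ldots,x^du^d),\qquad\ph(x)=x^1+\cdots+x^d,
$$
with superscripts for coordinates. Condition on the first step and on the ordering. The particles have equal weights and form a $(0,m,d)$-net, and the second step integrates $\Phi(v,u)=\ip{x(v)}u$.

Fix $r$ with $b^r\geq2(2b)^d$, and let $m\geq r$. In (\ref{owen}) keep only the indices for which $k_0>m-r$, one entry of $k$ is $r+1$, and the other entries are zero. For these $\lambda_{\bf k}=1$. They contribute
$$
\frac1N\,\|\Pi_{r+1}\iota\|_2^2\ \|x-P_{m-r}x\|_2^2,
$$
where $\iota(v)=v$, so the middle factor is a positive constant. The last factor is the mean squared distance from a particle to the centroid of its run of $b^r$ consecutive particles.

Put $\ell=b^{-\lfloor m/d\rfloor}\geq N^{-1/d}$. A $b$-adic cube of side $\ell$ holds at most $b^d$ particles, and an open ball of radius $\ell/2$ meets at most $2^d$ such cubes. So at least half of each run is at distance at least $\ell/2$ from its centroid, and the last factor is at least $\ell^2/8$. The conditional variance is therefore $\Omega(N^{-1-2/d})$, and hence so is the variance.
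\end{proof}

\section{Conjectures}

For a single smooth integral, scrambled nets have error $N^{-3/2}$ up to logarithms. Theorem \ref{sorted} shows that sorting loses this rate when $d\geq2$. Our lower bound of order $1/N$ uses discontinuous functions, so it does not rule the rate out for other filters.

\begin{conjecture}
For mixing models with sufficiently many bounded derivatives, there is a particle filter with nearly linear work per step whose error is $N^{-3/2}\log^{O(1)}N$, uniformly in time.
\end{conjecture}

The expansion in time would remain as it is. What is missing is a halving rule for which $\sum_i\eps_if(z_i)$ is much smaller than $1$ when $f$ is smooth and the points are numerous. The counters would have to balance first moments within the blocks, as well as numbers of points.

The Propp machine uses no randomness, and in dimension one alternation needs none. We expect that the same is true in every dimension.

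\begin{conjecture}
For mixing models there is a deterministic particle filter with nearly linear work per step whose error is $N^{-1}\log^{O(1)}N$, uniformly in time.
\end{conjecture}

Signs that balance all boxes to within a power of $\log N$ exist by the work of Beck \cite{B} on Tusn\'ady's problem. The question is whether they can be found deterministically in nearly linear time.

\section{Acknowledgements}

The plan of the proof is taken from \cite{CS}. The martingale and the contraction argument are standard in the theory of particle filters \cite{DelM}. Dyadic blocks of ranks go back to \cite{B}, and rounding one binary digit at a time is the method of \cite{LSV}. The balancing rule is that of \cite{ALS,DM}. The observation that it controls square sums of coefficients, and so combines Monte Carlo and quasi-Monte Carlo bounds, is from \cite{BJ}. The Hilbert curve estimate follows \cite{HO,LWDL}.

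\begin{thebibliography}{99}

\bibitem{ALS} R. Alweiss, Y. P. Liu and M. Sawhney, Discrepancy minimization via a self-balancing walk, \emph{Proc. STOC} (2021).

\bibitem{BJ} N. Bansal and H. Jiang, Quasi-Monte Carlo beyond Hardy--Krause, \emph{Proc. SODA} (2025).

\bibitem{B} J. Beck, Balanced two-colorings of finite sets in the square I, \emph{Combinatorica} {\bf 1} (1981).

\bibitem{CDG} F. C\'erou, P. Del Moral and A. Guyader, A nonasymptotic theorem for unnormalized Feynman--Kac particle models, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 47} (2011).

\bibitem{CE} J. N. Cooper and R. B. Ellis, Linearly bounded liars, adaptive covering codes, and deterministic random walks, arXiv:0909.0029.

\bibitem{CS} J. N. Cooper and J. Spencer, Simulating a random walk with constant error, \emph{Combin. Probab. Comput.} {\bf 15} (2006).

\bibitem{DelM} P. Del Moral, \emph{Feynman--Kac Formulae}, Springer, 2004.

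\bibitem{DM} R. Dwivedi and L. Mackey, Kernel thinning, \emph{J. Mach. Learn. Res.} {\bf 25} (2024).

\bibitem{GC} M. Gerber and N. Chopin, Sequential quasi Monte Carlo (with discussion), \emph{J. R. Stat. Soc. B} {\bf 77} (2015).

\bibitem{GCW} M. Gerber, N. Chopin and N. Whiteley, Negative association, ordering and convergence of resampling methods, \emph{Ann. Statist.} {\bf 47} (2019).

\bibitem{HO} Z. He and A. B. Owen, Extensible grids: uniform sampling on a space filling curve, \emph{J. R. Stat. Soc. B} {\bf 78} (2016).

\bibitem{LLB} S. Lacoste-Julien, F. Lindsten and F. Bach, Sequential kernel herding: Frank--Wolfe optimization for particle filtering, \emph{Proc. AISTATS} (2015).

\bibitem{LLT} P. L'Ecuyer, C. L\'ecot and B. Tuffin, A randomized quasi-Monte Carlo simulation method for Markov chains, \emph{Oper. Res.} {\bf 56} (2008).

\bibitem{LMLT} P. L'Ecuyer, D. Munger, C. L\'ecot and B. Tuffin, Sorting methods and convergence rates for Array-RQMC: some empirical comparisons, \emph{Math. Comput. Simulation} {\bf 143} (2018).

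\bibitem{LWDL} Y. Li, W. Wang, K. Deng and J. S. Liu, Stratification and optimal resampling for sequential Monte Carlo, \emph{Biometrika} {\bf 109} (2022).

\bibitem{LSV} L. Lov\'asz, J. Spencer and K. Vesztergombi, Discrepancy of set-systems and matrices, \emph{European J. Combin.} {\bf 7} (1986).

\bibitem{O97} A. B. Owen, Monte Carlo variance of scrambled net quadrature, \emph{SIAM J. Numer. Anal.} {\bf 34} (1997).

\bibitem{O98} A. B. Owen, Scrambling Sobol' and Niederreiter--Xing points, \emph{J. Complexity} {\bf 14} (1998).

\end{thebibliography}

\end{document}
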